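\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\gap}{\operatorname{gap}}
\title{Restrictions of H\"older Functions\\ to a Subset of a Sub-Riemannian Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

We prove the finiteness principle for the spaces $C^{k,\alpha}_X$ $(k\ge0,\ 0<\alpha\le1)$ defined by any system $X$ of H\"ormander vector fields. We also construct a bounded linear extension operator from any relatively compact subset. On a Carnot group the subset is arbitrary. The extension is an average of successive Lagrange interpolants, whose nodes are chosen by a lower bound for determinants of Vandermonde type.

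\section*{Introduction}

Let $X_1,\dots,X_p$ be smooth vector fields on a manifold $M$ whose iterated brackets span every tangent space (H\"ormander's condition). The control distance $d(x,y)$ is the infimum of the times needed to join $x$ to $y$ by a curve with $\gamma'=\sum a_iX_i(\gamma)$, $\sum a_i^2\le1$. For a word $I=(i_1,\dots,i_j)$ we put $X_I:=X_{i_1}\cdots X_{i_j}$ and $|I|:=j$. The space $C^{k,\alpha}_X(M)$ consists of the functions whose distributional derivatives $X_IF$ $(|I|\le k)$ are continuous and for which
$$
\|F\|:=\max_{|I|\le k}\sup|X_IF|+\max_{|I|=k}\sup_{x\ne y}\frac{|X_IF(x)-X_IF(y)|}{d(x,y)^\alpha}<\infty .
$$
For a function $f$ on a subset $E$, we put
$$
\|f\|_N:=\sup_{S\subset E,\ \#S\le N}\ \inf\{\|F\|:\ F=f\text{ on }S\}.
$$
Two problems arise.
\begin{enumerate}
\item \textbf{Finiteness problem}: \textit{Are there $N$ and $C$, independent of $E$, such that every $f$ with $\|f\|_N<\infty$ has an extension of norm at most $C\|f\|_N$?}
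\item \textbf{Linearity problem}: \textit{Can this extension be made linear in $f$?}
\end{enumerate}

For the coordinate fields of $\R^n$ both answers are affirmative. The case $n=1$ goes back to Whitney \cite{W}, the case $k=1$ is due to Brudnyi and Shvartsman \cite{BS1}, \cite{BS2}, and the general case to Fefferman \cite{F1}, \cite{F2}. Bierstone and Milman \cite{BM} and Shvartsman \cite{Sh} showed that $N=2^D$ suffices, where $D$ is the dimension of the space of $k$-jets.

On Carnot groups, the extension of fully prescribed jets was obtained in \cite{FSS} and \cite{VP}. Zimmerman \cite{Z} proved a finiteness principle for curves with values in the Heisenberg group, which is a different question. Carruth, Frei-Pearson, Israel and Klartag \cite{CFIK} gave a coordinate-free proof of Fefferman's theorem and announced work on Carnot groups. Whitney's problem on these groups is also the subject of a recent preprint of Drake, Israel and Zimmerman \cite{DIZ}. We have not been able to consult its full text, and we claim no priority for any part of the group case that it contains. For general H\"ormander systems and $k\ge1$ we know of no earlier solution of either problem.

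In \ref{main} we answer both problems affirmatively for every H\"ormander system, every $k$ and every $\alpha\in(0,1]$, with $E$ ranging over the subsets of a compact set. No equiregularity is assumed. On a Carnot group $E$ is arbitrary, and the Euclidean value $N=2^D$ remains valid. The case $\alpha=1$ also settles the interpolation of finite data in the $C^{k+1}_X$ norm (see \ref{finite}).

Our starting point is an idea of Izumi \cite{I}. If the Vandermonde determinant of a nodal set is large relative to its scale, then the values at the nodes control the jet at that scale. An arbitrary set need not contain such nodes. So we attach to each ball the largest size of a determinant of this type that is bounded below there, and call it the rank. The rank does not increase as the ball shrinks. We show in \ref{stable} that repeated Lagrange interpolation along any nested sequence of balls is stable. The result depends on the sequence, and we average over all sequences.

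This suffices for $\alpha<1$, and a reader interested only in that case may omit \S\ref{ideals} and \S\ref{lip}. For $\alpha=1$ the dependence on the sequence must be summable over the scales. The Euclidean proofs use translation invariant complements of ideals of jets, and these do not exist even on the Heisenberg group (see \ref{heis}). We use complements invariant under the stabilizer of the ideal.

We do not treat general moduli of continuity, nor the class $C^k_X$ on infinite sets. For $\alpha=1$ we give no explicit value of $C$.

\section{H\"older functions and their jets}\label{jets}

Put $s:=k+\alpha$. Until \S\ref{last} we work on a bounded open set $\Omega\subset\R^n$, and $d$ and $\|F\|$ are taken in $\Omega$. The fields are smooth and satisfy H\"ormander's condition near $\overline\Omega$. We fix an open set $O\Subset\Omega$ and assume $E\subset O$. The constants implied in $\lesssim$ are independent of $E$, of the functions, and of points and scales. We use the standard fact that $(F\circ\gamma)'=\sum a_i(X_iF)\circ\gamma$ along the curves above whenever $F$ and the $X_iF$ are continuous.

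Let $G$ be a Carnot group with unit $e$ and dilations $u\mapsto\lambda\cdot u$. Let $Z_1,\dots,Z_p$ be left invariant fields forming a basis of its first layer. Let $\J=\bigoplus_{j\le k}\J_j$ be the space of polynomials on $G$ of weighted degree at most $k$. An element $A\in\J$ is determined by the vector $(Z_IA(e))_{|I|\le k}$ (see \cite{FS}, Chapter 1), whose Euclidean length we denote by $|A|$. We put
$$
L_gA(u):=A(gu),\qquad \Delta_\lambda A(u):=A(\lambda\cdot u).
$$
Let $\PP$ be a space of finite dimension $D$ of functions smooth near $\overline\Omega$, with a Euclidean norm $|P|$. We assume the following.

\medskip
\noindent$(*)$ \textit{For every $x$ near $\overline\Omega$, the vectors $(X_IP(x))_{|I|\le k}$ $(P\in\PP)$ form the same space as the vectors $(Z_IA(e))_{|I|\le k}$ $(A\in\J)$. For $x\in\Omega$, this space contains $(X_IF(x))_{|I|\le k}$ for all $F\in C^{k,\alpha}_X(\Omega)$.}
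\medskip

The general case will be reduced to this one in \S\ref{last}. For $0<t\le1$, define the normalized jet $J_{x,t}F\in\J$ by
$$
Z_I(J_{x,t}F)(e)=t^{|I|-s}X_IF(x)\quad(|I|\le k).
$$
By Leibniz's rule, $t^sJ_{x,t}$ takes products to products truncated at degree $k$. Let $S_{x,1}:\J\to\PP$ be the right inverse of $J_{x,1}$ with values orthogonal to its kernel. It is smooth in $x$. Then $S_{x,t}:=t^sS_{x,1}\Delta_{1/t}$ is a right inverse of $J_{x,t}$, and $T_x:=S_{x,t}J_{x,t}$ is independent of $t$. For $P\in\PP$ we put
$$
\|P\|_{x,t}:=|J_{x,t}P|+t^{-\alpha}|P|.
$$
The definitions give $\|P\|\lesssim|P|$ and
\begin{gather}
|S_{x,t}A|\lesssim t^{s-j}|A|\ \ (A\in\J_j),\qquad |A|\le\|S_{x,t}A\|_{x,t}\lesssim|A|\ \ (A\in\J),\label{S}\\
(t'/t)^s\|P\|_{x,t'}\le\|P\|_{x,t}\le(t'/t)^\alpha\|P\|_{x,t'}\quad(t'\le t).\label{scale}
\end{gather}
Let $\B\subset G$ be a sufficiently large closed ball about $e$ in exponential coordinates. It is stable under inversion.

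\begin{lemma}\label{taylor}
If $d(x,y)\le20t$, there exists $g\in\B$ such that, for all $F\in C^{k,\alpha}_X$, $P\in\PP$ and $A\in\J$,
\begin{enumerate}
\item $|J_{y,t}F-L_gJ_{x,t}F|\lesssim\|F\|$;
\item $\|P\|_{y,t}\lesssim\|P\|_{x,t}$;
\item $\|S_{x,t}A-S_{y,t}L_gA\|_{y,t}\lesssim t|A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Join $x$ to $y$ in time at most $21t$ by a curve $\gamma$ with coefficients $a_i$. Solve $g'(\theta)=\sum a_i(t\theta)Z_i(g(\theta))$, $g(0)=e$, and let $g$ be the end point. The functions
$$
c_I(\theta):=t^{|I|-s}X_IF(\gamma(t\theta))-Z_I(J_{x,t}F)(g(\theta))
$$
vanish at $0$ and satisfy $c_I'=\sum_i a_i(t\theta)c_{iI}$ for $|I|<k$. For $|I|=k$ the second term is constant, so that $|c_I|\lesssim\|F\|$. Integration gives (1).

If $F=P$, we have $|c_I|\lesssim t^{1-\alpha}|P|$ for $|I|=k$. Hence
$$
|J_{y,t}P-L_gJ_{x,t}P|\lesssim t\|P\|_{x,t},
$$
which gives (2). For $P=S_{x,t}A$ it also gives $\|T_yP-S_{y,t}L_gA\|_{y,t}\lesssim t|A|$. Finally, $P-T_yP=(T_x-T_y)P$ has zero jet at $y$, and $|(T_x-T_y)P|\lesssim t|P|\lesssim t^{1+\alpha}|A|$. This proves (3).
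\end{proof}

We recall two facts on small closed balls $B(x,t)$ of $d$ centred in $O$. Their volumes are doubling \cite{NSW}. There are smooth cut-off functions $0\le\chi\le1$, equal to $1$ on $B(x,t)$ and supported in $B(x,2t)$, with $|X_I\chi|\lesssim t^{-|I|}$ for $|I|\le k+1$ (\cite{NS}; the ratio $2$ is obtained by covering with smaller balls). Multiplying the fields by a small constant, which preserves $(*)$, we may assume these facts for $t\le 20$.

Put $t_l:=2^{-l}$ $(l\ge0)$ and choose a maximal $t_l$-separated subset of $O$. A \textit{cell of level} $l$ is a pair $q=(l,x_q)$ with $x_q$ in this subset. Normalizing cut-off functions, we obtain smooth functions $\theta_q\ge0$ on $O$, supported in $B(x_q,2t_l)$, such that at each level
\begin{equation}\label{unity}
\sum_q\theta_q=1,\qquad \sum_q|X_I\theta_q|\lesssim t_l^{-|I|}\quad(|I|\le k+1).
\end{equation}
We abbreviate the index $(x_q,t_l)$ to $q$ and put $B_q:=B(x_q,6t_l)$. We write $q'\le q$ if the level of $q'$ is at least that of $q$ and $B_{q'}\subset B_q$. We say that $q$ \textit{passes through} $x$ if $d(x,x_q)\le2t_l$. If $q$ and $q'$ pass through a common point and $q'$ has the larger level, then $q'\le q$.

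\section{Nodal sets and their rank}

By a \textit{measure} we mean a finite real linear combination $\nu$ of Dirac deltas. The points of its support are its \textit{nodes}. We put
\begin{align*}
\|\nu\|_q&:=\sup\{|\nu(P)|:\ P\in\PP,\ \|P\|_q\le1\},\\
\tau_q(\nu)&:=\sup\{|\nu(F)|:\ \|F\|+|J_qF|\le1\}.
\end{align*}

\begin{lemma}\label{transport}
Let $q'\le q$ have levels $l'\ge l$. Then
\begin{enumerate}
\item $\|P\|_q\lesssim2^{-\alpha(l'-l)}\|P\|_{q'}$ and $\|\nu\|_{q'}\lesssim2^{-\alpha(l'-l)}\|\nu\|_q$;
\item $\|\nu\|_q\lesssim\tau_q(\nu)\lesssim\tau_{q'}(\nu)+\|\nu\|_q$;
\item if $l'=l+1$, then $\|P\|_{q'}\lesssim\|P\|_q$ and $\tau_q(\nu)\lesssim\tau_{q'}(\nu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The assertion (1) and the first half of (3) follow from \eqref{scale} and \ref{taylor}, (2). The first inequality of (2) follows from $\|P\|+|J_qP|\lesssim\|P\|_q$. Suppose that $\|F\|+|J_qF|\le1$, and put $y:=x_{q'}$. Then $|J_{y,t_l}F|\lesssim1$ by \ref{taylor}, so that $\|T_yF\|_q\lesssim1$ by \eqref{S}. Further, $F-T_yF$ has bounded norm and zero jet at $y$. Applying $\nu$ to these two parts of $F$, we obtain the rest of (2). The second half of (3) follows from (2) and the dual form of the first half.
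\end{proof}

Let us put
$$
n_0:=0,\quad n_r:=2^{r-1}\ (r\ge1),\quad m_r:=\max(1,n_r),\quad N:=2^D .
$$
Thus $n_r+m_r=n_{r+1}$ and $N=n_{D+1}$. Let $\Lambda\ge1$ be a constant, to be fixed in \ref{reduce}. A \textit{frame of rank} $r$ at $q$ is an $r$-dimensional space $W$ of measures, all carried by one set of at most $n_r$ points of $E\cap B_q$, such that
$$
\tau_q(\nu)\le\Lambda^r\|\nu\|_q\quad(\nu\in W).
$$
Since $\tau_q(\nu)>0$ for $\nu\ne0$, a frame embeds in $\PP^*$, and $r\le D$.

\begin{remark}
Up to constants, the inequality says that $|\det(\nu_i(P_j))|$ is bounded below for some $\nu_1,\dots,\nu_r\in W$ and $P_1,\dots,P_r\in\PP$ with $\tau_q(\nu_i)\lesssim1$, $\|P_j\|_q\lesssim1$. In $\R^n$, take $r=D$, $\nu_i=t^{-s}\delta_{a_i}$ and $P_j=t^s((x-x_q)/t)^{\beta_j}$. Then this is the Vandermonde condition (4) of \cite{I}, 4.1. We allow smaller determinants, and divided differences in place of values.
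\end{remark}

The \textit{rank} of $q$ is the largest rank $r$ of a frame at any cell $q'\le q$. We fix such a frame and denote it by $W_q$. If $q\le q_0$, the rank of $q$ is at most that of $q_0$, and \ref{transport} gives
\begin{equation}\label{frame}
\tau_{q_0}(\nu)\le C\Lambda^r\|\nu\|_{q_0}\quad(\nu\in W_q),
\end{equation}
with $C$ independent of $\Lambda$.

\begin{proposition}\label{reduce}
The following holds for a suitable $\Lambda$. Suppose that $q\le q_0$ have the same rank $r$. Let $\mu$ be a measure on at most $m_r$ points of $E\cap B_q$ with $\tau_q(\mu)\le1$. Then there exists $\lambda\in W_q$ such that
$$
\|\mu-\lambda\|_{q_0}\le1,\qquad\tau_{q_0}(\mu-\lambda)\lesssim1.
$$
\end{proposition}

\begin{proof}
The constants in this proof are independent of $\Lambda$. Choose $\lambda\in W_q$ minimizing $b:=\|\mu-\lambda\|_{q_0}$. By \ref{transport} we have $\|\lambda\|_q\lesssim1+b$. Hence \eqref{frame} and \ref{transport}, (2) give
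$$
\tau_{q_0}(\mu-\lambda)\lesssim\tau_q(\mu-\lambda)+b\lesssim\Lambda^r(1+b).
$$
It remains to exclude $b>1$. In that case consider $\nu=\lambda'+c(\mu-\lambda)$ with $\lambda'\in W_q$, $c\in\R$. Minimality gives $|c|b\le\|\nu\|_{q_0}$, and hence $\|\lambda'\|_{q_0}\le2\|\nu\|_{q_0}$. Therefore $\tau_{q_0}(\nu)\le C'\Lambda^r\|\nu\|_{q_0}$. Take $\Lambda\ge C'$. Then $W_q+\R\mu$, which has at most $n_{r+1}$ nodes, is a frame of rank $r+1$ at $q_0$. This is a contradiction.
\end{proof}

From now on $\Lambda$ is fixed and absorbed in the constants.

\section{Successive Lagrange interpolation}

An \textit{interpolation space} for $q$ is a subspace $U_q\subset\PP$ such that $\dim U_q=\dim W_q$ and
\begin{equation}\label{interp}
\|P\|_q\lesssim\sup\{|\nu(P)|:\ \nu\in W_q,\ \|\nu\|_q\le1\}\quad(P\in U_q).
\end{equation}
The right side is the distance from $P$ to the annihilator $W_q^\perp\subset\PP$. So we may take the orthogonal complement of $W_q^\perp$ for the quadratic form $|J_qP|^2+t_l^{-2\alpha}|P|^2$. We call this the \textit{default choice}. It will be modified only for $\alpha=1$.

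Let $f$ be a function on $E$, let $q_u\ge q_{u+1}\ge\cdots$ be cells of levels $u,u+1,\dots$, and let $P_{u-1}\in\PP$. By \eqref{interp}, the conditions
\begin{equation}\label{rec}
P_l-P_{l-1}\in U_{q_l},\qquad\nu(f-P_l)=0\quad(\nu\in W_{q_l})
\end{equation}
determine $P_u,P_{u+1},\dots$ uniquely. They are linear in $(f,P_{u-1})$. Let $e_l$ be the supremum of $|\mu(f-P_l)|$ over the measures $\mu$ on at most $m_r$ points of $E\cap B_{q_l}$ with $\tau_{q_l}(\mu)\le1$, where $r$ is the rank of $q_l$.

\begin{proposition}\label{stable}
Suppose that $|\mu(f-P_{u-1})|\le c\,\tau_{q_u}(\mu)$ for all measures $\mu$ on at most $N$ points of $E\cap B_{q_u}$. Then
$$
\|P_l-P_{l-1}\|_{q_l}+e_l\lesssim c\quad(l\ge u).
$$
\end{proposition}

\begin{proof}
Put $b_l:=\|P_l-P_{l-1}\|_{q_l}$. The levels split into at most $D+1$ intervals on which the rank is constant. Consider one of them, with first level $a$ and rank $r$. Assume that
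\begin{equation}\label{start}
|\mu(f-P_{a-1})|\le c'\,\tau_{q_a}(\mu)
\end{equation}
for all $\mu$ on at most $n_{r+1}$ points of $E\cap B_{q_a}$. For the first interval this holds with $c'=c$.

By \eqref{frame} and \eqref{interp} we have $b_a\lesssim c'$. In the same way, using \ref{transport}, (3) and $n_r\le m_r$, we have $b_{l+1}\lesssim e_l$ for $l$ in the interval.

Let $\mu$ be as in the definition of $e_l$, and take $\lambda\in W_{q_l}$ from \ref{reduce} applied to $q_l\le q_a$. Since $\lambda(f-P_l)=0$,
$$
\mu(f-P_l)=(\mu-\lambda)(f-P_{a-1})-(\mu-\lambda)(P_l-P_{a-1}).
$$
The measure $\mu-\lambda$ has at most $n_{r+1}$ nodes. Hence
$$
e_l\lesssim c'+\|P_l-P_{a-1}\|_{q_a}\lesssim y_l:=c'+\sum_{v=a}^l2^{-\alpha(v-a)}b_v .
$$
It follows that $y_{l+1}\le(1+C2^{-\alpha(l+1-a)})y_l$. The product of these factors converges. So $e_l$ and $b_l$ are $\lesssim c'$ throughout the interval.

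The next interval has a rank $r'<r$, so that $n_{r'+1}\le m_r$. The bound for the last $e_l$ and \ref{transport}, (3) therefore give \eqref{start} for that interval, with $Cc'$ in place of $c'$.
\end{proof}

\section{Invariant complements of homogeneous ideals}\label{ideals}

For subspaces $V,V'$ of a normed space, let $\gap(V,V')\in[0,1]$ be the least $\varepsilon$ such that every vector $v$ of either subspace lies within $\varepsilon\|v\|$ of the other. Our norms are uniformly equivalent to Euclidean ones. So, when $\dim V=\dim V'$, a bound in one direction gives a comparable bound in the other. We identify subspaces of $\J$ with their orthogonal projections.

We use \L ojasiewicz's inequality (\cite{BCR}, \S2.6): if $\phi,\psi\ge0$ are continuous semialgebraic functions on a compact semialgebraic set and $\phi$ vanishes wherever $\psi$ does, then $\phi\le C\psi^\kappa$ for some $C$ and $\kappa\in(0,1]$.

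Let $\I$ be the set of \textit{homogeneous ideals}, that is, graded subspaces $V=\bigoplus V_j\subset\J$ with $\J_iV_j\subset V_{i+j}$ for $i+j\le k$. It is compact and semialgebraic.

\begin{proposition}\label{gauge}
There are graded complements $U(V)$ of $V\in\I$ in $\J$ and a number $\kappa\in(0,1]$ such that
$$
\gap\bigl(L_gU(V),L_{g'}U(V')\bigr)\lesssim\gap(L_gV,L_{g'}V')^\kappa
\quad(g,g'\in\B;\ V,V'\in\I).
$$
\end{proposition}

\begin{remark}\label{heis}
We cannot ask $U(V)$ to be invariant under all translations. Take the Heisenberg group with coordinates $x,y,z$, take $k=2$, and let $V$ be generated by $x,y$. A complement $U$ contains some $A\in z+V$. If $U$ were invariant, it would contain $\partial_zA=1$, and its elements of degree at most $1$ would be the constants. Then both right invariant horizontal derivatives of $A$ would be constant. Taking the bracket gives $\partial_zA=0$, a contradiction.
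\end{remark}

\begin{proof}[Proof of \ref{gauge}]
\textit{Step 1.} Let $V\in\I$, and let $\h$ be a graded subalgebra such that $L_hV=V$ for $h\in H:=\exp\h$. We describe $V$ by the argument of the fundamental theorem of Hopf modules \cite{Sw}.

Choose a graded linear complement $\mathfrak z$ of $\h$. The map $(h,z)\mapsto h\exp z$ from $H\times\mathfrak z$ to $G$ commutes with dilations and is a diffeomorphism near the origin. Hence it is a global diffeomorphism, polynomial in both directions. We use $(h,z)$ as coordinates. Let $V^0$ consist of the elements of $V$ depending only on $z$.

For $A\in V_j$ write $L_{h'}A=\sum a_i(h')A_i$ with distinct monomials $a_i$. Then $A_i\in V$, and $A_i$ is homogeneous of degree $j-\deg a_i$. Evaluating at $(h,z)$ with $h'=h^{-1}$, and then at $(e,z)$ with $h'=h$, we get
$$
A(e,z)=\sum a_i(h^{-1})A_i(h,z),\qquad A(h,z)=\sum a_i(h)A_i(e,z).
$$
Since $V$ is an ideal, the first equality shows that $A\mapsto A(e,\cdot)$ maps $V$ into $V^0$. The second then shows that $V$ is the part of degree at most $k$ of $\R[H]\otimes V^0$. In particular, the graded dimensions of $V^0$ are determined by those of $V$ and $\h$.

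Let $\mathcal M(V,\h)$ be the space of degree preserving linear maps $\Phi:\J\to V$ which commute with all $L_h$ $(h\in H)$. The formula
$$
\Phi A(h,z)=\Phi^0(L_hA)(z)
$$
identifies it with the space of all degree preserving linear maps $\Phi^0:\J\to V^0$. So $\dim\mathcal M(V,\h)$ depends only on the graded dimensions of $V$ and $\h$. Moreover, $\mathcal M(V,\h)$ contains a projection onto $V$, namely the identity of $\R[H]$ tensored with a graded projection onto $V^0$.

\textit{Step 2.} The stabilizer $\{g:L_gV=V\}$ is a closed subgroup stable under dilations. So it is $\exp\h(V)$ for a graded subalgebra $\h(V)$. Let $\A(V)$ be the non-empty affine space of projections onto $V$ belonging to $\mathcal M(V,\h(V))$. The graph of $\A$ is semialgebraic. We claim that
\begin{equation}\label{lsc}
V^i\to V\text{ in }\I,\quad\Pi\in\A(V)\quad\Longrightarrow\quad\operatorname{dist}(\Pi,\A(V^i))\to0 .
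\end{equation}
It suffices to prove this along a subsequence of any given sequence $V^1,V^2,\dots$. So we may assume that $\h(V^i)$ converges to a graded subalgebra $\h\subset\h(V)$ and that all graded dimensions are constant. Limits of elements of $\mathcal M(V^i,\h(V^i))$ lie in $\mathcal M(V,\h)$, and these spaces have equal dimensions by Step 1. Hence they converge to $\mathcal M(V,\h)$, and there are $\Phi_i\in\mathcal M(V^i,\h(V^i))$ tending to $\Pi$. The restriction $\Phi_i|_{V^i}$ is close to the identity. Then $(\Phi_i|_{V^i})^{-1}\Phi_i$ belongs to $\A(V^i)$ and tends to $\Pi$.

\textit{Step 3.} On every compact semialgebraic $Y\subset\I$ there is a continuous semialgebraic selection $\Pi(V)\in\A(V)$. We recall the known induction on $\dim Y$ (cf. \cite{FK}, \cite{AT}). The orthogonal projection onto the affine space $\A(V)$ is semialgebraic in $V$. It is therefore continuous outside a closed semialgebraic subset $Y'\subset Y$ of smaller dimension. Take a selection on $Y'$, extend it to a continuous semialgebraic matrix function on $Y$ (\cite{BCR}, \S2.6), and project its value at $V$ onto $\A(V)$. The result is continuous also at the points of $Y'$, by \eqref{lsc}.

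\textit{Step 4.} Take $Y=\I$ and put $U(V):=\ker\Pi(V)$. Suppose that $L_gV=V'$ with $V,V'\in\I$, $g\in G$. Applying dilations, we have $L_{\lambda\cdot g}V=V'$ for all $\lambda>0$. Letting $\lambda\to0$, we get $V=V'$. Thus $g$ stabilizes $V$, and $L_gU(V)=U(V')$. So the left side of the asserted inequality vanishes wherever the right side does, and \L ojasiewicz's inequality applies.
\end{proof}

The next lemma is a quantitative form of a principle used in \cite{CFIK}: under dilations, a subspace changes appreciably only at boundedly many scales.

\begin{lemma}\label{orbit}
Let $V\subset\J$ be a subspace and put $V_l:=\Delta_{2^{-l}}V$. For every $\beta>0$, the sum $\sum_l\gap(V_l,V_{l+1})^\beta$ is bounded independently of $V$.
\end{lemma}

\begin{proof}
Decompose a Pl\"ucker vector of $V$ by weight as $\sum w_j$. Then $\sum2^{-lj}w_j$ is a Pl\"ucker vector of $V_l$. Two given non-zero terms have equal length for exactly one real value of $l$. The number of these values is bounded. If $l$ is at distance at least $\rho$ from all of them, one term exceeds each of the others by a factor of at least $2^\rho$. Since the Pl\"ucker embedding is bi-Lipschitz, we then have $\gap(V_l,V_{l+1})\lesssim2^{-\rho}$.
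\end{proof}

\section{Interpolation spaces in the Lipschitz case}\label{lip}

In this section $\alpha=1$.

\begin{lemma}\label{mult}
Let $q$ be a cell of level $l$ through $y$, let $t:=t_l$, and let $\nu$ be a measure on $B_q$.
\begin{enumerate}
\item We have $|\nu(P-T_yP)|\lesssim t\,\tau_q(\nu)\|P\|_q$ for $P\in\PP$.
\item Let $\xi\in\J_i$ and $A\in\J_j$ be unit vectors with $i+j\le k$, and put $\phi:=t^{-s}S_{y,t}\xi$. Then
$$
\tau_q(\phi\nu)\lesssim\tau_q(\nu),\qquad
\bigl|\nu(S_{y,t}(\xi A))-(\phi\nu)(S_{y,t}A)\bigr|\lesssim t\,\tau_q(\nu).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function equal to $1$ on $B_q$ and supported in $B(x_q,12t)$. Suppose that $R$ is smooth, that $J_{y,t}R=0$ and that $|X_IR|\lesssim t$ for $|I|=k+1$. Integration along curves from $y$ and Leibniz's rule give $|X_I(\chi R)|\lesssim t^{k+2-|I|}$ for $|I|\le k+1$. Hence $|\nu(R)|=|\nu(\chi R)|\lesssim t\,\tau_q(\nu)$.

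This applies to $R=P-T_yP$ when $\|P\|_q\le1$, since then $|P|\le t$. By \eqref{S} and the multiplicativity of jets, it also applies to $R=S_{y,t}(\xi A)-\phi\,S_{y,t}A$.

It remains to estimate $\tau_q(\phi\nu)$. By \eqref{S} and \ref{taylor}, we have $|X_I(\chi\phi)|\lesssim t^{-|I|}$ for $|I|\le k+1$. Let $\|F\|+|J_qF|\le1$ and $|I|\le k$. On $B(x_q,14t)$ we have $|X_IF|\lesssim t^{k+1-|I|}$, and $X_IF$ is Lipschitz along horizontal curves with constant $\lesssim t^{k-|I|}$. Leibniz's rule gives $\|\chi\phi F\|+|J_q(\chi\phi F)|\lesssim1$, as required.
\end{proof}

By \ref{mult}, (1), if $t_l$ is small, then
\begin{equation}\label{iso}
\|\nu\|_q\lesssim|\nu\circ S_{y,t_l}|\lesssim\|\nu\|_q
\end{equation}
for the measures on $B_q$ with $\tau_q(\nu)\lesssim\|\nu\|_q$. This includes all $\nu\in W_{q'}$ with $q'\le q$. We put
$$
\widehat V_q:=\{A\in\J:\ \nu(S_qA)=0\ \ (\nu\in W_q)\}.
$$
Fix a small constant $\varepsilon_0>0$. If $t_l\le\varepsilon_0$ and the minimum of $\gap(\widehat V_q,L_gV)$ over $(g,V)\in\B\times\I$ is at most $\varepsilon_0$, we take a minimizing pair and put
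\begin{equation}\label{rule}
U_q:=S_qL_gU(V).
\end{equation}
Otherwise we keep the default choice. By compactness, $L_gU(V)$ is uniformly transversal to $L_gV$, and hence to $\widehat V_q$. So \eqref{iso} shows that \eqref{rule} is an interpolation space.

For $x\in O$, let $\varepsilon_l(x)$ be the maximum of $\gap(U_q,U_{q'})$ over the cells $q,q'$ through $x$ of levels $l,l+1$. The gap is measured in the norm $\|\cdot\|_{x,t_l}$.

\begin{proposition}\label{flat}
We have $\sum_l\varepsilon_l(x)\lesssim1$.
\end{proposition}

\begin{proof}
Every cell through $x$ has rank at most that of every cell through $x$ of smaller level. So, apart from at most $D$ levels, the levels form at most $D+1$ intervals on each of which all cells through $x$ have one rank $r$. It suffices to bound the sum uniformly over each finite subinterval $[a,b]$ of such an interval. Since $\varepsilon_l\le1$, we may discard a bounded number of levels. Thus we assume that $a<l<b$ and that $\rho_l:=2^{a-l}$ is small. Note that $t_l\le\rho_l$.

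Fix cells $q_a,q_b$ through $x$ of levels $a,b$. We put $W:=W_{q_b}$ and
$$
V_l:=\{A\in\J:\ \nu(S_{x,t_l}A)=0\ \ (\nu\in W)\}.
$$
Then $V_{l+1}=\Delta_{1/2}V_l$.

Let $q$ be a cell of level $l$ through $x$. Apply \ref{reduce} to $q\le q_a$ and use \ref{transport}, (1). We see that every measure $\mu$ on at most $m_r$ points of $E\cap B_q$ lies within $C\rho_l\tau_q(\mu)$ of $W_q$ for $\|\cdot\|_q$. By \eqref{frame} and equality of dimensions, $\gap(W,W_q)\lesssim\rho_l$ in $\PP^*$. Let $g\in\B$ be given by \ref{taylor} for the pair $(x_q,x)$. Then \ref{taylor}, (3) and \eqref{iso} yield
\begin{equation}\label{near}
\gap(\widehat V_q,L_g^{-1}V_l)\lesssim\rho_l .
\end{equation}

Next we show that $V_l$ is close to $\I$. Let $\xi,A,\phi$ be as in \ref{mult} with $y=x$, and let $\nu\in W$, $\|\nu\|_q\le1$. The measure $\phi\nu$ has at most $m_r$ nodes, and $\tau_q(\phi\nu)\lesssim1$. By the preceding paragraph it lies within $C\rho_l$ of some $\nu'\in W$ with $\|\nu'\|_q\lesssim1$. Hence
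$$
|\nu(S_{x,t_l}(\xi A))|\lesssim|\nu'(S_{x,t_l}A)|+\rho_l\lesssim\operatorname{dist}(A,V_l)+\rho_l .
$$
Taking the supremum over $\nu$ and using \eqref{iso}, we obtain
$$
\operatorname{dist}(\xi A,V_l)\le C_1\operatorname{dist}(A,V_l)+C_1\rho_l
$$
with a constant $C_1$. On the set of all subspaces of $\J$, the function
$$
\gap(V,\Delta_{1/2}V)+\max_{\xi,A}\bigl(\operatorname{dist}(\xi A,V)-C_1\operatorname{dist}(A,V)\bigr)_+
$$
is continuous and semialgebraic, and its zeros lie in $\I$. Let $V_l'\in\I$ be nearest to $V_l$. \L ojasiewicz's inequality gives a constant $\kappa'\in(0,1]$ such that
$$
\eta_l:=\rho_l+\gap(V_l,V_l')\lesssim\bigl(\rho_l+\gap(V_l,V_{l+1})\bigr)^{\kappa'} .
$$
By \ref{orbit}, we have $\sum_l\eta_l^\kappa\lesssim1$.

Discarding boundedly many further levels, we may assume $\eta_l$ so small that, by \eqref{near}, the rule \eqref{rule} applies to every cell $q$ of level $l$ through $x$. The translated ideal chosen in that rule lies within $C\eta_l$ of $L_g^{-1}V_l'$. Hence \ref{gauge} and \ref{taylor}, (3) give
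$$
\gap\bigl(U_q,S_{x,t_l}U(V_l')\bigr)\lesssim\eta_l^\kappa .
$$
Since $V_l'$ is graded, $\gap(V_l',V_{l+1}')\lesssim\eta_l+\eta_{l+1}$. Since $U(V'_{l+1})$ is graded, its images under $S_{x,t_l}$ and $S_{x,t_{l+1}}$ coincide. Using \ref{gauge} again, we obtain $\varepsilon_l(x)\lesssim\eta_l^\kappa+\eta_{l+1}^\kappa$ whenever neither $l$ nor $l+1$ was discarded.
\end{proof}

\section{Averages of interpolants}

We return to $0<\alpha\le1$.

\begin{theorem}\label{local}
Assume $(*)$. There are smooth functions $H_0,H_1,\dots$ on $O$, linear in $f$, with the following properties. If $\|f\|_N\le1$, then, with $H_{-1}:=0$,
\begin{enumerate}
\item $|H_l-f|\lesssim t_l^s$ on $E$;
\item $|X_I(H_l-H_{l-1})|\lesssim t_l^{s-|I|}$ for $|I|\le k+1$;
\item $|X_IH_l|\lesssim1$ for $|I|=k+1$, provided that $\alpha=1$.
\end{enumerate}
\end{theorem}

\begin{remark}
The value $H_l(x)$ is the expectation of an interpolant along a random sequence of cells through $x$. Random choices were used for Lipschitz extension by Lee and Naor \cite{LN}. Here they let us prove (2) by comparing each interpolant only with its own predecessor.
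\end{remark}

\begin{proof}[Proof of \ref{local}]
A \textit{path} is a sequence $\pi=(q_0,\dots,q_l)$ of cells of levels $0,\dots,l$ passing through a common point of $O$. Define $P_0^\pi,\dots,P_l^\pi$ by \eqref{rec}, starting from $P_{-1}^\pi:=0$. We put
$$
H_l:=\sum_\pi\theta_\pi P_l^\pi,\qquad\theta_\pi:=\theta_{q_0}\cdots\theta_{q_l}.
$$
We have $\sum\theta_\pi=1$. Only paths through $x$ contribute to $H_l$ and its derivatives at $x$.

At level $0$ we have $|J_qF|\lesssim\|F\|$. Hence $|\mu(f)|\lesssim\tau_{q_0}(\mu)$ for the measures on at most $N$ points of $E$. So \ref{stable} applies with $c\lesssim1$. If $q$ passes through $x\in E$, then $\tau_q(\delta_x)\lesssim t_l^s$ by \ref{taylor}. The bound for $e_l$ therefore gives (1). For a path through any $x\in O$ we also obtain
\begin{equation}\label{incr}
\|P_l^\pi-P_{l-1}^\pi\|_{x,t_l}\lesssim1 .
\end{equation}
In particular $|X_I(P_l^\pi-P_{l-1}^\pi)(x)|\lesssim t_l^{s-|I|}$ for $|I|\le k+1$, and $|P_l^\pi|\lesssim\sum t_v^\alpha\lesssim1$.

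Let us distribute the letters of a word of length $j\le k+1$ among the factors of $\theta_\pi$ of levels at most $u$. By \eqref{unity}, the sum of the absolute values of the resulting terms, over all distributions and all paths, is
\begin{equation}\label{leib}
\lesssim\Bigl(\sum_{v\le u}t_v^{-1}\Bigr)^j\lesssim t_u^{-j}.
\end{equation}
Indeed, a level which receives no letter contributes the factor $\sum_q\theta_q=1$. Since
$$
H_l-H_{l-1}=\sum_\pi\theta_\pi(P_l^\pi-P_{l-1}^\pi),
$$
the assertion (2) follows from \eqref{incr} and \eqref{leib}.

Now let $\alpha=1$. Let $\pi,\pi'$ be paths through $x$ which differ only at level $u$. We claim that
\begin{equation}\label{infl}
\|P_l^\pi-P_l^{\pi'}\|_{x,t_u}\lesssim
\begin{cases}\varepsilon_u(x)&(u<l),\\ 1&(u=l).\end{cases}
\end{equation}
The case $u=l$ follows from \eqref{incr}. For $u<l$, put $R:=P_{u+1}^\pi-P_{u+1}^{\pi'}$. It is annihilated by $W_{q_{u+1}}$. It is also a signed sum of four increments of bounded norm, lying in $U_{q_u}$, $U_{q'_u}$ and $U_{q_{u+1}}$. So it lies within $C\varepsilon_u(x)$ of $U_{q_{u+1}}$, and \eqref{interp} gives $\|R\|_{q_{u+1}}\lesssim\varepsilon_u(x)$. From level $u+2$ on, the differences $P_v^\pi-P_v^{\pi'}$ obey \eqref{rec} with zero data and initial value $R$. By \ref{transport}, we may apply \ref{stable} to them with $c\lesssim\varepsilon_u(x)$. Summing their increments by means of \eqref{scale}, we obtain \eqref{infl}.

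Expand $X_IH_l(x)$, $|I|=k+1$, by Leibniz's rule. The terms in which no $\theta_q$ is differentiated have a bounded sum, because $|P_l^\pi|\lesssim1$. Group the other terms by the largest level $u$ that is differentiated and by the number $j\ge1$ of letters falling on $\theta_\pi$. For a non-empty word $I'$, we have $\sum_{q_u}X_{I'}\theta_{q_u}(x)=0$. So we may replace $P_l^\pi$ by $P_l^\pi-P_l^{\pi'}$, where $\pi'$ is $\pi$ with $q_u$ changed to one fixed cell of level $u$ through $x$. This difference receives $k+1-j$ letters. By \eqref{leib} and \eqref{infl}, the group contributes at most $Ct_u^{-j}\cdot\varepsilon_u(x)t_u^j$ if $u<l$, and at most $C$ if $u=l$. Now (3) follows from \ref{flat}.
\end{proof}

\section{Finiteness and linear extension}\label{last}

We use the following lifting theorem (\cite{RS}; \cite{HM} for the last assertion). Suppose that the brackets of $X_1,\dots,X_p$ of length at most $m$ span $\R^n$ at $x_0$. Let $n(p,m)$ be the dimension of the free nilpotent Lie algebra of step $m$ on $p$ generators. Then, near $(x_0,0)\in\R^n\times\R^{n(p,m)-n}$, there are smooth fields
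$$
\widetilde X_i=X_i+\sum_ju_{ij}(x,h)\frac{\partial}{\partial h_j}
$$
which satisfy H\"ormander's condition of step $m$ and are free up to that step. For such fields the numbers $\widetilde X_IF(y)$ $(|I|\le m)$ at any one point $y$ can be prescribed arbitrarily by a smooth function $F$.

\begin{theorem}\label{main}
Let $k\ge0$ and $0<\alpha\le1$. Suppose that we are in one of the following cases.
\begin{enumerate}
\item The fields $X_1,\dots,X_p$ satisfy H\"ormander's condition on $M$, and $E$ is a subset of a compact set $K$. The brackets of length at most $m$ span at each point of $K$, where $m\ge\max(k,1)$. We put $D:=\binom{n(p,m)+k}{k}$.
\item $M$ is a Carnot group, the $X_i$ are a left invariant basis of its first layer, and $E$ is any subset. We let $D$ be the dimension of the space of polynomials of weighted degree at most $k$.
\end{enumerate}
Put $N:=2^D$. Then there is a linear operator $T$ from the space of functions $f$ on $E$ with $\|f\|_N<\infty$ into $C^{k,\alpha}_X(M)$ such that
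$$
Tf=f\ \text{ on }E,\qquad\|Tf\|\le C\|f\|_N .
$$
The constant $C$ depends only on $M$, $X$, $k$, $\alpha$ and, in the first case, $K$.
\end{theorem}

\begin{remark}
Every extension $F$ satisfies $\|F\|\ge\|f\|_N$. Thus $f$ is extendable if and only if $\|f\|_N<\infty$, and $Tf$ has the least possible norm up to the factor $C$.
\end{remark}

\begin{proof}[Proof of \ref{main}]
We first construct smooth functions $F_l$ on $M$, linear in $f$, which have the three properties of $H_l$ in \ref{local}. In the estimates we assume $\|f\|_N\le1$.

In the case (1), take $x_0\in K$ and lift the fields to a neighbourhood of the closure of a small product $\Omega=\Omega_0\times\Omega_1$ containing $(x_0,0)$. Let $G$ be the free nilpotent group of step $m$ on $p$ generators. Let $\PP$ be the space of ordinary polynomials of degree at most $k$ in $(x,h)$. The enveloping algebra of $G$ agrees with the free associative algebra in degrees at most $m$. Hence the vectors $(Z_IA(e))_{|I|\le k}$ are arbitrary. So are the vectors $(\widetilde X_IP(y))_{|I|\le k}$, by the lifting theorem and because they depend only on the ordinary $k$-jet. Thus $(*)$ holds.

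Take a smaller product neighbourhood $O=O_0\times O_1\Subset\Omega$, and put $\widetilde f(x,h):=f(x)$ on $(E\cap O_0)\times O_1$. Horizontal curves project to horizontal curves with the same coefficients. So pulling back a function from $M$ does not increase its norm, and $\|\widetilde f\|_N\le1$. Let $H_l$ be given by \ref{local} for $\widetilde f$. For $\chi\in C_c^\infty(O_0)$ and $\psi\in C_c^\infty(O_1)$ with $\int\psi=1$, we put
$$
F_l^\chi(x):=\chi(x)\int H_l(x,h)\psi(h)\,dh .
$$
Then $|F_l^\chi-\chi f|\lesssim t_l^s$ on $E$. For smooth $H$ and $\Psi\in C_c^\infty(O)$, integration by parts in $h$ gives
$$
X_i\int H\Psi\,dh=\int(\widetilde X_iH)\Psi\,dh+\int H\Bigl(\widetilde X_i\Psi+\Psi\sum_j\frac{\partial u_{ij}}{\partial h_j}\Bigr)dh .
$$
By iteration, $\sup|X_I\int H\Psi\,dh|\lesssim\max_{|I'|\le|I|}\sup|\widetilde X_{I'}H|$. Hence the estimates (2) and (3) of \ref{local} pass to $F_l^\chi$. Cover $K$ by finitely many sets $O_0$, take subordinate functions $\chi$ with sum $1$ on $K$, and put $F_l:=\sum_\chi F_l^\chi$.

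In the case (2), take $G:=M$, $\PP:=\J$ and bounded neighbourhoods $O\Subset\Omega$ of $e$. A linear relation among the functionals $A\mapsto Z_IA(e)$ on $\J$ is a relation among the operators $Z_I$ (\cite{FS}, Chapter 1). Since $\J$ is left invariant, $(*)$ holds. Take a partition of unity $\{\chi\}$ subordinate to left translates of $O$, with bounded overlap and with uniformly bounded $X_I\chi$ $(|I|\le k+1)$. Apply \ref{local} to the part of $E$ in each translate, and let $F_l$ be the sum of the products $\chi H_l$. The constants are the same for all translates.

In both cases, $X_IF_l$ converges uniformly for $|I|\le k$. We put $Tf:=\lim F_l$. This is linear in $f$, equals $f$ on $E$, and has bounded derivatives up to order $k$. Let $|I|=k$. If $\alpha<1$, the property (2) gives
$$
|X_ITf(x)-X_ITf(y)|\lesssim\sum_l\min\bigl(t_l^\alpha,\ t_l^{\alpha-1}d(x,y)\bigr)\lesssim d(x,y)^\alpha .
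$$
If $\alpha=1$, the functions $X_IF_l$ are uniformly Lipschitz for $d$ by the property (3), and so is their limit.
\end{proof}

\begin{corollary}\label{finite}
For finite $E$, the statement \ref{main} also holds with the norm $\max_{|I|\le k+1}\sup|X_IF|$ on smooth functions in place of $\|F\|$.
\end{corollary}

\begin{proof}
This norm majorizes a constant multiple of the norm of $C^{k,1}_X$. Take the functions $F_l$ above for $\alpha=1$. Fix $\phi_x\in C_c^\infty(M)$ $(x\in E)$, equal to $1$ at $x$ and to $0$ at the other points of $E$. Then
$$
F_l+\sum_{x\in E}\bigl(f(x)-F_l(x)\bigr)\phi_x
$$
is a smooth extension, linear in $f$. The first term has norm $\lesssim\|f\|_N$ for every $l$. So has the second, once $l$ is large enough in terms of $E$.
\end{proof}

\end{document}
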